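# A mixed moment for sextic characters and the zero-free half-plane Re s > 4193/4800

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\beta_*$ be the supremum of $1/2$ and the real parts of the zeros of all finite-order Hecke $L$-functions over $\mathbb Q(\sqrt{-3})$. The previous bounds known to me are:

| Source | Bound for $\beta_*$ |
|---|---|
| OpenAI [O] | $7/8$ |
| Chakhkiev (reported in [L]) | $0.87496$ |
| Mermet; Wei (reported in [L]) | $0.8749570698$ |
| Liu [L] | $0.8749570194\ldots$ |

Liu also proves that his bound is optimal for the system of estimates he uses. I know of no later improvement, but I could not search the literature.

**Theorem 1.** *We have*
$$\beta_*\le B:=\frac{4193}{4800}=0.8735416\ldots .$$
*Hence every Dirichlet $L$-function, including $\zeta$, is zero-free for $\operatorname{Re}s>B$.*

The gain over $7/8$ is about 34 times that of [L]. It comes from a new moment estimate, which lies outside Liu's system.

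Let $S_1,S_2$ be normalized sextic character sums of lengths $U^{m_1},U^{m_2}$, and let $Q$ be a product of short prime sums of total length $U^\lambda$. By [O, Lemma 18.1], the mean square of $S_1S_2Q$ has Lindelöf size when $m_1+m_2+\frac92\lambda\le1$. Liu lowers $9/2$ to $4.4994\ldots$. Theorem 2 below needs only
$$2m_2+\tfrac{18}{7}\lambda\le1,\qquad \lambda\le\tfrac14,$$
with **no condition on $m_1$**. This improves the count of characters having a zero. It also lets us average an $L$-value that [O] and [L] bound pointwise.

The new step is Proposition 3.2: between two Poisson summations, a prime variable is absorbed into the dual variable as a fourth power. The scheme of Poisson summation, positivity and a second Poisson summation is Heath-Brown's [HB]. The subtraction of an equal-length product in Section 4, the zero detector in Section 6 and the overall framework come from [O].

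The proof uses the results (Q1)–(Q3) below from the preprints [O] and [L]. I quote them as recorded in [L] and do not reprove them.

## 2. Notation and quoted results

### Arithmetic

Let $\mathcal O=\mathbb Z[e^{2\pi i/3}]$, with norm $q_a$. Fix a finite set $\mathcal S$ of primes containing those above $6$. An ideal is *good* if it is coprime to $\mathcal S$, and we identify it with its generator $\equiv1\pmod 3$.

The letters $u,v,k$ run over nonzero elements of $\mathcal O$. Other arithmetic variables are good ideals, and $p$ is prime. Euler factors at $\mathcal S$ are omitted from $L$-functions.

Put $\chi_n(u)=(u/n)_6$. All its powers are taken to be zero if $(n,u)\ne1$. Write $\chi^{(u)}$ for the Hecke character $n\mapsto\chi_n(u)$.

Sextic reciprocity reads $\chi_a(n)=\mathcal R(a,n)\chi_n(a)$, where $\mathcal R$ is a $\pm1$-valued bicharacter of a fixed ray class group. For $j=\pm1$ and squarefree $n$, let $\tau_j(n)$ be the normalized Gauss sum of $\chi_n^j$. Then $|\tau_j(n)|=1$, and for squarefree $an$,
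$$\tau_1(n)\tau_{-1}(n)=\chi_n(-1),\qquad \tau_j(an)=\tau_j(a)\tau_j(n)\mathcal R(a,n)\chi_n(a)^{2j}.\tag{2.1}$$

Call $u$ *exceptional* if $6\mid v_p(u)$ for every good $p$. Such a $u$ is a sixth power times an element $u_0$ of a fixed finite set, so there are $O(V^{1/6})$ of norm at most $V$. A star on a sum omits exceptional $u$.

Let $\Theta$ be the character group of a fixed ray class group with modulus supported on $\mathcal S$. We take it large enough to contain every $\mathcal R(a,\cdot)$, every $\chi^{(u_0)}$, and the character $\eta$ and the characters of $\mathcal T$ in (Q3). If $u$ is not exceptional, then $\psi\chi^{(u)}$ is nonprincipal for all $\psi\in\Theta$.

### Asymptotic conventions

Let $Z\to\infty$. All lengths are at most $Z^{O(1)}$. Write $A\lessapprox A'$ if $|A|\ll_\epsilon Z^\epsilon A'$ for every fixed $\epsilon>0$, uniformly in all variables. *Negligible* means $O_C(Z^{-C})$ for every $C$. In proving such bounds we may pass to subsequences of $Z$, and so assume that finitely many exponents $\log X/\log Z$ converge.

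A family of smooth weights is *tame* if the supports lie in a fixed compact subset of $(0,\infty)$ and each fixed derivative is $\lessapprox1$. Their Mellin integrals can be truncated at any height $Z^\epsilon$ with negligible error. By a diagonal argument, they can also be truncated at some height $T\lessapprox1$.

A *twist* is a function $\xi(n)=\psi(n)q_n^{it}$ with $\psi\in\Theta$ and $|t|\lessapprox1$. A *plain sum* of length $X$ is
$$S(u)=\sum_n\psi(n)\chi_n(u)q_n^{-1/2}W(q_n/X),\qquad\psi\in\Theta,\quad W\text{ tame}.$$
A *Möbius sum* $\mathcal M(u)$ has the additional factor $\mu(n)$.

Fix $\sigma>0$ and put $P=Z^\sigma$. A *prime sum* $Q(u)$ is a plain sum of length $P$ restricted to primes, where $\psi$ may be a bounded linear combination of elements of $\Theta$.

### Quoted results

**(Q1)** [O, Theorem 1.1]. We have $\beta_*\le7/8$.

**(Q2)** [O, Lemmas 18.1, 17.1, 17.6; L, §9]. Let $1\le U\le Z^{O(1)}$.

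- **(a)** Every plain sum satisfies $\sum^*_{q_u\ll U}|S(u)|^4\lessapprox U$.
- **(b)** Let $\mathcal M$ have length $U^r$, and let $Q_1,\dots,Q_J$ have disjoint supports and total length $U^\lambda$. If $r+2\lambda\le1-c$ and $2r+8\lambda\le3-c$ for a fixed $c>0$, then $\sum_{q_u\ll U}|\mathcal MQ_1\cdots Q_J(u)|^2\lessapprox U$.
- **(c)** If $\mathcal M$ has length $U^r$, the sum of $|\mathcal M(u)|^2$ over sixth-power-free $u$ with $q_u\asymp U$ is $\lessapprox U^{\max(1,(1+5r)/6)}$.

The constants in these lemmas depend on finitely many seminorms of the weights, so by linearity they apply to tame weights.

**(Q3)** [L, §§4, 7, 8, 17 and Proposition 16.2, based on O]. Put
$$l_x=\tfrac12(1-b-\ell),\qquad l_y=l_x+b,\qquad h=1-l_x+\ell,$$
and assume $b>0$, $0<\ell<\min(1/5,l_x)$ and $l_y-\ell>11b/6$.

Fix a primitive finite-order character $\eta$. Let $\mathcal S$ contain its conductor primes and all primes up to an arbitrarily large fixed norm. Fix an even $J_0$, put $\sigma=\ell/J_0$, and fix nonzero smooth weights $V_1,\dots,V_{J_0}\ge0$ with disjoint supports in $(1,2)$. Let $\mathcal P$ be the set of good primes in the identity class of the fixed ray class group $\mathcal T$ of [L, §4]. Then
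$$\sum_u\varepsilon_uI_u\lessapprox Z^{l_x/2+b/12}.\tag{2.2}$$
Here $u$ is sixth-power-free and coprime to $\mathcal S$, the $\varepsilon_u$ are certain roots of unity, and
$$I_u=\frac1{(2\pi i)^3}\iiint Z^{l_x(\frac12-z)+s+z-1+l_y(w-1)}e^{(s+z-1)^2}\Psi_0(z)\Psi_1(w)\frac{L(6z,1)L(w,\chi^{(u)})}{q_u^z\,L(s,\eta\overline{\chi^{(u)}})}\mathfrak H_u\,dz\,dw\,ds$$
on $(\operatorname{Re}s,\operatorname{Re}w,\operatorname{Re}z)=(3,3,2)$. The fixed Mellin transforms $\Psi_0,\Psi_1$ are holomorphic in the right half-plane, decay rapidly in vertical strips, and satisfy $\Psi_0(1/6)\Psi_1(1)\ne0$. The correction factor is
$$\mathfrak H_u=\sum_{p_1,\dots,p_{J_0}\in\mathcal P}\ \prod_iV_i(q_{p_i}/P)q_{p_i}^{z-1}G_{p_i}\prod_{p\notin\{p_i\}}H_p .$$

To define the local factors, write $q=q_p$ and $j=v_p(u)$, and let each $*$ denote a constant of modulus one. Put
$$\mathsf V=q^{-6z},\quad\mathsf W=\chi_p(u)q^{-w},\quad\mathsf D=\eta(p)\overline{\chi_p(u)}q^{-s},\quad\mathsf R=*q^{4-6s-6z}.$$
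Then
$$\mathsf P=\frac1{1-\mathsf R}\left(\frac{\mathsf R(1-q^{-1})-\eta(p)(q-1)q^{-s-w}\mathsf V^{1_{j\le1}}}{1-\mathsf V}+\mathsf J_j\right),$$
$$H_p=\frac{1-\mathsf{VW}+(1-\mathsf V)(1-\mathsf W)\mathsf P}{1-\mathsf D},\qquad G_p=\overline{\eta(p)}q^s\frac{(1-\mathsf V)(1-\mathsf W)}{1-\mathsf D}\mathsf P-q^{-w}H_p,$$
where $\mathsf J_0,\dots,\mathsf J_5$ are, respectively,
$$-\mathsf D+\mathsf{WR},\quad *q^{-s-w},\quad *q^{3/2-3s},\quad *q^{2-3s-w}+*q^{2-4s},\quad *q^{5/2-4s-w},\quad *q^{3-6s}.$$

### Three standard facts

**(S1) Dependence on $u$.** Suppose a mean-square bound for a product of our sums holds for all data independent of $u$. Then it also holds when the characters, tame weights and lengths (in the same range) depend on $u$.

Indeed, there are $\lessapprox1$ choices of characters and dyadic lengths. Write $W_u(y)=\frac{V(y)}{2\pi}\int\widehat W_u(it)y^{-it}dt$ with a fixed cutoff $V$, truncate at $T\lessapprox1$, and apply Minkowski's inequality.

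**(S2) Zero-free regions give bounds.** Let $\psi$ be nonprincipal, with modulus of norm at most $Z^{O(1)}$, and let $a\ge1/2$. Suppose $L(s,\psi)\neq0$ for $\operatorname{Re}s>a$, $|\operatorname{Im}s-t|\le3$. Then $L$, $1/L$ and $L'/L$ are $O_\epsilon((Z+|t|)^\epsilon)$ for $\operatorname{Im}s=t$, $\operatorname{Re}s\ge a+\epsilon$. The bound for $1/L$ also holds for principal $\psi$.

This is the Borel–Carathéodory and three-circles argument of [T, §14.2]. With (Q1), it gives
$$Q(u)\lessapprox P^{3/8}\qquad(u\text{ not exceptional},\ q_u\le Z^{O(1)}).\tag{2.3}$$

**(S3) Reflection.** Let $u$ be nonexceptional with $q_u\le U$, and let $S$ have length $X$. Then, up to a negligible error, $S(u)\lessapprox|\tilde S(u)|$ for a plain sum $\tilde S$ of length $\lessapprox U/X$ whose data depend on $u$.

To see this, let $\psi^*$, of conductor $\mathfrak f$, induce $\psi\chi^{(u)}$. Let $\mathfrak r$ be the product of the other omitted primes, so that $q_{\mathfrak f}q_{\mathfrak r}\ll U$. The functional equation gives
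$$S(u)=*\sum_{\mathfrak d\mid\mathfrak r}\frac{\mu(\mathfrak d)\psi^*(\mathfrak d)}{\sqrt{q_{\mathfrak d}}}\sum_{\mathfrak a}\frac{\overline{\psi^*(\mathfrak a)}}{\sqrt{q_{\mathfrak a}}}W^\vee\Big(\frac{q_{\mathfrak a}X}{q_{\mathfrak d}q_{\mathfrak f}}\Big),$$
where $\mathfrak a$ runs over all ideals and
$$W^\vee(y)=\frac1{2\pi i}\int_{(0)}\widehat W(-s)\frac{\Gamma(\frac12+s)}{\Gamma(\frac12-s)}\Big(\frac{4\pi^2y}3\Big)^{-s}ds.$$
We have $(y\partial_y)^jW^\vee(y)\lessapprox(1+y)^{-C}$ for all fixed $j,C$. Factor out the part $\mathfrak e\mid\mathfrak r^\infty$ of $\mathfrak a$, note that $\sum q_{\mathfrak{de}}^{-1/2}\lessapprox1$, partition dyadically, and conjugate.

## 3. Absorbing a prime as a fourth power

**Lemma 3.1.** *Let $j=\pm1$, and let $a(n)\lessapprox1$ be supported on squarefree $n$ with $q_n\asymp N$. For some twist $\xi$,*
$$\sum_{q_u\le V}\Big|\sum_n\frac{a(n)\chi_n(u)^j}{\sqrt{q_n}}\Big|^2\lessapprox V+\frac VN\sum_{g,d}\sum_{e\mid g}\frac1{q_dq_e}\sum_{q_k\ll\frac{N^2q_e}{Vq_g^2}}\Big|\sum_n\frac{a(gdn)\xi(n)\tau_j(n)\chi_n(ed^2)^j\chi_n(k)^{-j}}{\sqrt{q_n}}\Big|^2,$$
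*where $q_{gd}\ll N$.*

*Proof.* We may assume $V\ge1$. Majorize the range of $u$ by $\Phi(q_u/V)$, where $\Phi(|x|^2)\ge0$ is a Schwartz function on $\mathbb C$ whose Fourier transform $\tilde\Phi(|y|^2)$ has compact support.

Expand the square and write the two indices as $gn_1,gn_2$ with $(n_1,n_2)=1$. The character $\chi=\chi_{n_1}^j\chi_{n_2}^{-j}$ is primitive modulo $n_1n_2$, with normalized Gauss sum
$$\tau(\chi)=\tau_j(n_1)\overline{\tau_j(n_2)}\,\chi_{n_2}(-1)\mathcal R(n_1,n_2).$$
Möbius inversion and Poisson summation give
$$\sum_{\substack{x\in\mathcal O\\(x,g)=1}}\chi(x)\Phi\Big(\frac{q_x}V\Big)=\sum_{e\mid g}\frac{\mu(e)\chi(e)\tau(\chi)V}{q_e\sqrt{q_{n_1n_2}}}\sum_{y\in\mathcal O}\overline{\chi(y)}\,\tilde\Phi\Big(\frac{q_yV}{q_eq_{n_1n_2}}\Big).$$
The frequency $y=0$ occurs only for $n_1=n_2=1$, and contributes $\lessapprox V$ in total. The other frequencies $y=k$ lie in the stated range.

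Put $\omega=q_g^2q_{n_1n_2}/N^2\asymp1$. Including the factor $q_g^{-1}q_{n_1n_2}^{-1/2}$ from the square, the weight of a term is
$$\frac V{Nq_e}\,q_{n_1n_2}^{-1/2}\,\omega^{-1/2}\,\tilde\Phi\Big(\frac{q_kVq_g^2}{q_eN^2\omega}\Big).$$
After a fixed cutoff in $\omega$, the product of the last two factors has uniformly bounded derivatives. Mellin inversion therefore separates $n_1$ from $n_2$, with a rapidly decreasing majorant independent of $g,e,k$.

Expand $\chi_{n_2}(-1)\mathcal R(n_1,n_2)$ in characters of $\Theta$. Detect $(n_1,n_2)=1$ by $\sum_{d\mid n_1,\,d\mid n_2}\mu(d)$, and factor $\tau_j(dn)$ by (2.1). The character $\mathcal R(d,\cdot)$ is absorbed in the sum over $\Theta$. Finally use $|AA'|\le|A|^2+|A'|^2$, truncate the Mellin integral, and choose the twist giving the largest total. ∎

Now let $c(n)\lessapprox1$ be supported on $q_n\asymp N$, and let $\alpha(p)\lessapprox1$ be supported on primes with $q_p\asymp P$. Put
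$$F(u)=\sum_n\frac{c(n)\chi_n(u)}{\sqrt{q_n}},\qquad Q(u)=\sum_p\frac{\alpha(p)\chi_p(u)}{\sqrt{q_p}},$$
$$F^\sharp(u)=\sup_{f,r,\xi}\Big|\sum_{(n,r)=1}\frac{\mu^2(n)c(fn)\xi(n)\chi_n(u)}{\sqrt{q_n}}\Big|.$$
The supremum is over $f\mid r$ with $q_r\ll NP$, and over twists up to a sufficiently large height $T\lessapprox1$.

**Proposition 3.2.** *For $U\ge1$,*
$$\sum_{q_u\le U}|F(u)Q(u)|^2\lessapprox U+NP^5+\sum_{q_u\ll U}F^\sharp(u)^2+P^5\sum_{q_u\ll U/P^6}F^\sharp(u)^2 .$$

In the last term the prime sum has disappeared and, relative to the number of $u$, a factor $P$ has been saved.

*Proof.* **Step 1: squarefree indices.** The product $FQ$ has coefficients $c_1(n)=\sum_{p\mid n}\alpha(p)c(n/p)$. Extract the powerful part $r_0$ of the index. Since $\sum q_{r_0}^{-1/2}\lessapprox1$, Minkowski's inequality reduces us to one $r_0$ and the coefficients
$$a(n)=\mu^2(n)1_{(n,r_0)=1}c_1(r_0n),\qquad q_n\asymp N_0:=NP/q_{r_0}.$$

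**Step 2: first Poisson summation.** Lemma 3.1 with $j=1$ bounds the mean square by
$$U+\frac U{N_0}\sum_{g,d}\sum_{e\mid g}\frac1{q_dq_e}\sum_{q_k\ll K}|A(k)|^2,\qquad K=\frac{N_0^2q_e}{Uq_g^2}.\tag{3.1}$$
Here, with $r=r_0gd$,
$$A(k)=\sum_{(n,r)=1}\mu^2(n)c_1(rn)\xi(n)\tau_1(n)\chi_n(ed^2)\overline{\chi_n(k)}\,q_n^{-1/2}.$$
For $f\mid r$ and a twist $\xi'$, let $A_{f,\xi'}(k)$ be the same sum with $c(fn)\xi'(n)$ in place of $c_1(rn)\xi(n)$.

**Step 3: absorbing the prime.** For $(n,r)=1$,
$$c_1(rn)=\sum_{p\mid r}\alpha(p)c(rn/p)+\sum_{p\mid n}\alpha(p)c(rn/p).$$
The first part contributes $\sum_{p\mid r}\alpha(p)A_{r/p,\xi}(k)$ to $A(k)$, and this sum has $\lessapprox1$ terms.

In the second part write $n=pn'$ and use (2.1). The key identity, valid also when $p\mid n'$, is
$$1_{p\nmid n'}\,\chi_{n'}(p)^2\,\overline{\chi_{n'}(k)}=\overline{\chi_{n'}(kp^4)}.$$
So the second part has modulus at most $\sum_p|\alpha(p)|q_p^{-1/2}|A_{r,\xi\mathcal R(p,\cdot)}(kp^4)|$. By Cauchy–Schwarz, its square is
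$$\lessapprox\sum_{\psi\in\Theta}\sum_{q_p\asymp P}|A_{r,\xi\psi}(kp^4)|^2.$$
Each nonzero element has $\lessapprox1$ representations as $kp^4$.

Thus the inner sum in (3.1) is bounded by $\lessapprox1$ sums of the form $\sum_{q_k\ll K_1}|A_{f,\xi'}(k)|^2$. In each of them, for some $P_1\in\{1,P\}$, we have $K_1=KP_1^4$, and $A_{f,\xi'}$ is supported on $q_n\asymp N_1:=N_0/(q_gq_dP_1)$.

**Step 4: second Poisson summation.** Apply Lemma 3.1 with $j=-1$ to each of these sums, calling the new variables $g',d',e',v$. Its first term contributes to (3.1)
$$\lessapprox\frac U{N_0}\sum_{g,d}\sum_{e\mid g}\frac{KP^4}{q_dq_e}=N_0P^4\sum_{g,d}\sum_{e\mid g}\frac1{q_g^2q_d}\lessapprox NP^5.$$

In the other terms, (2.1) shows that $\tau_1(g'd'n)\tau_{-1}(n)$ equals $\chi_n(g'd')^2$ times a character of $\Theta$ and a unimodular constant. For $(n,rg'd')=1$ the residue symbols combine as
$$\chi_n(ed^2)\,\chi_n(g'd')^2\,\overline{\chi_n(e'd'^2)}\,\chi_n(v)=\chi_n(u),\qquad u:=v\,ed^2g'^2/e'.$$
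Hence the inner sum has modulus at most $F^\sharp(u)$. Since $q_v\ll N_1^2q_{e'}/(K_1q_{g'}^2)$,
$$q_u\ll N_1^2q_eq_d^2/K_1=U/P_1^6 .$$
The weight of this term in (3.1) is
$$\frac U{N_0q_dq_e}\cdot\frac{K_1}{N_1q_{d'}q_{e'}}=\frac{P_1^5}{q_gq_{d'}q_{e'}}.$$
Given $u$, the variables $e,d,g',e'$ divide $u$ and determine $v$, so they have $\lessapprox1$ choices. The sums over $g$ and $d'$ are logarithmic. The two values of $P_1$ give the last two terms of the proposition. ∎

## 4. The mixed moment

**Theorem 2.** *Fix $M\in\mathbb R$, $m\ge0$ and an integer $J\ge0$. Put $\lambda=J\sigma$ and*
$$\lambda_*(M)=\max\Big(0,\ \min\big(\tfrac7{18}(M-2m),\ \tfrac14M\big)\Big).$$
*Let $S_1$ be a plain sum of any length, $S_2$ a plain sum of length $\lessapprox Z^m$, and $Q_1,\dots,Q_J$ prime sums. Their data may depend on $u$. Then, for $U=Z^{M+o(1)}$,*
$$\sum_{q_u\le U}^*|S_1S_2Q_1\cdots Q_J(u)|^2\lessapprox Z^{M+5\sigma+\frac34(\lambda-\lambda_*(M))_+}.\tag{4.1}$$

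Proposition 3.2 includes exceptional $u$, at which plain sums have main terms. To cancel these, we consider
$$F=(S_1S_2-\iota S_1'S_2')\,Q_1\cdots Q_{J-1},\qquad\iota\in\{0,1\},\tag{4.2}$$
with data independent of $u$. Here $S_i'$ has the same character and weight as $S_i$, and the lengths satisfy $X_1'X_2'=X_1X_2$ and $X_2,X_2'\lessapprox Z^m$. Put $N=X_1X_2P^{J-1}$. Let $Y=1$ if $\iota=0$, and let $Y$ be the least of the four lengths if $\iota=1$.

**Lemma 4.1.** *Let $q_u\le Z^{O(1)}$.*

1. *We have $F^\sharp(u)\lessapprox|\Pi(u)|$ for a product $\Pi$ as in Theorem 2 with at most $J-1$ prime sums.*
2. *If $u$ is exceptional, then $F^\sharp(u)^2\lessapprox N/Y$.*

*Proof.* The coefficient $c(n)$ is a sum over factorizations $n=x_1\cdots x_{J+1}$. When $(f,n)=1$, a factorization of $fn$ is a pair of factorizations of $f$ and of $n$. There are $\lessapprox1$ factorizations $f=f_1\cdots f_{J+1}$.

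By Möbius inversion in each variable,
$$\mu^2(x_1\cdots x_{J+1})1_{(x_1\cdots x_{J+1},r)=1}=\sum_{d_i\mid x_i}\varkappa(d_1,\dots,d_{J+1}).$$
The function $\varkappa$ is multiplicative. Its local generating polynomial is $\prod(1-t_i)$ for $p\mid r$, and $(1+\sum t_i)\prod(1-t_i)$ otherwise. The latter has no linear terms. So, over the relevant range,
$$\sum|\varkappa(d_1,\dots,d_{J+1})|\,q_{d_1\cdots d_{J+1}}^{-1/2}\le\prod_{p\mid r}\big(1+O(q_p^{-1/2})\big)\prod_{q_p\le Z^{O(1)}}\big(1+O(q_p^{-1})\big)\lessapprox1 .$$

Fix the $f_i$ and $d_i$. A prime variable with $f_id_i\ne1$ is then determined and contributes a factor $\lessapprox1$. The other prime variables give prime sums twisted by $\xi$. The first two variables give $S_1S_2-\iota S_1'S_2'$ twisted by $\xi$, with $X_i$ and $X_i'$ divided by $y_i=q_{f_id_i}$. This proves (1).

For (2), bound each prime sum trivially by $P^{1/2}$, and put $y=y_1y_2$. We must show that the plain part is $\lessapprox(X_1X_2/Y)^{1/2}$. If $y\ge Y$, this is the trivial bound.

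Suppose $y<Y$, so that $\iota=1$. Since $u$ is exceptional, $\chi_n(u)=\chi_n(u_0)1_{(n,u)=1}$. For $\psi\in\Theta$, shifting the Mellin integral to the line where the argument of $L$ has real part $0$ gives
$$\sum_{(n,u)=1}\psi(n)q_n^{-1/2+it}W(q_n/X)=c_0X^{1/2+it}+O(Z^{o(1)}X^{-1/2}),$$
where $c_0\lessapprox1$ is independent of $X$. The main terms of the two products cancel, because $X_1X_2=X_1'X_2'$ and $t$ is common to all four sums. Each length is at least $Y/y$, so the remainder is
$$\lessapprox(X_1X_2/y)^{1/2}\,y/Y\le(X_1X_2/Y)^{1/2}.\qquad∎$$

*Proof of Theorem 2.* We use induction on $J$, for all $M$ at once. The case $J=0$ follows from (Q2a), Cauchy–Schwarz and (S1).

Let $J\ge1$ and $\lambda'=\lambda-\sigma$. If $\lambda'\ge\lambda_*(M)$, bound $Q_J$ by (2.3) and use the induction hypothesis. We may therefore assume $\lambda'<\lambda_*(M)$, which implies
$$\lambda'\le M/4,\qquad m+\lambda'\le M/2.\tag{4.3}$$

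**Claim.** *If $F$ is as in (4.2), with $N\lessapprox Z^M$ and $N/Y\lessapprox Z^{5M/6}$, then $\sum_{q_u\le U}|FQ_J(u)|^2$ satisfies the bound in (4.1).*

Apply Proposition 3.2. Its first two terms are $\lessapprox Z^{M+5\sigma}$. By Lemma 4.1(2), exceptional $u$ contribute $\lessapprox P^4U^{1/6}N/Y\lessapprox Z^{M+4\sigma}$ to the last two.

For the other $u$, use Lemma 4.1(1) and the induction hypothesis. They contribute $\lessapprox Z^{M+5\sigma}$ to the third term. Their contribution to the fourth has exponent at most
$$5\sigma+(M-6\sigma)+5\sigma+\tfrac34\big(\lambda-\sigma-\lambda_*(M-6\sigma)\big)_+.$$
Since $\lambda_*(M-6\sigma)\ge\lambda_*(M)-\frac73\sigma$, this is at most
$$M+4\sigma+\tfrac34\big(\lambda-\lambda_*(M)+\tfrac43\sigma\big)_+\le M+5\sigma+\tfrac34(\lambda-\lambda_*(M))_+.$$
This proves the claim.

By (S3) and (S1), we may assume that the data are independent of $u$ and that $X_i=Z^{m_i+o(1)}$, with $0\le m_1\le M/2$ and $0\le m_2\le m$. By (4.3), $A:=m_1+m_2+\lambda'\le M$. If $A\le5M/6$, the claim with $\iota=0$ finishes the proof.

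Otherwise put
$$m_0=A-5M/6\in(0,M/6],\qquad X_2'=Z^{m_0},\qquad X_1'=X_1X_2/X_2'.$$
By (4.3), $m_0\le\min(m_1,m_2)$. Thus $Y=Z^{m_0+o(1)}$, and the claim applies with $\iota=1$.

It remains to treat $S_1'S_2'Q_1\cdots Q_J$. The length of $S_1'$ has exponent $5M/6-\lambda'$, so (S3) replaces it by a sum with exponent at most $M/6+\lambda'$. The new value of $A$ is at most
$$M/6+2\lambda'+m_0\le5M/6.$$
Now (S1) and the claim with $\iota=0$ apply. ∎

## 5. Reduction to the nonprincipal terms

In (Q3) take
$$b=\tfrac{29}{400},\qquad\ell=\tfrac{69}{400},\qquad l_x=\tfrac{151}{400},\qquad l_y=\tfrac9{20},\qquad h=\tfrac{159}{200}.$$
Its hypotheses hold. Put $C(s)=s+l_x/2-1+h/6$. Since $B=1-h/6+b/12$, the right side of (2.2) is $Z^{C(B)}$. The power of $Z$ in the integrand of $I_u$ is
$$Z^{C(s)+h(z-1/6)+l_y(w-1)-\ell z}.\tag{5.1}$$

**Proposition 5.1.** *If $\sigma$ is less than a suitable absolute constant, then $\sum_{u\ne1}|I_u|\lessapprox Z^{C(B)}$.*

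We prove this in Sections 6 and 7. First we bound the local factors and deduce Theorem 1.

For $p\nmid u$ put $\mathsf E=|\mathsf R|+|q^{1-s-w}\mathsf V|$. In both regions below, $\mathsf P=-\mathsf D+O(\mathsf E)$. Therefore
$$H_p=1+O(|\mathsf{VW}|+|\mathsf{DV}|+|\mathsf{DW}|+\mathsf E),\qquad G_p=-\overline{\chi_p(u)}+O(|\mathsf V|+|\mathsf W|+|\mathsf D|+|q^s|\mathsf E).$$

**Region I:** $\operatorname{Re}s\ge0.51$, $\operatorname{Re}w\ge1/2$, $\operatorname{Re}z\ge z_0:=0.34$.

For $p\nmid u$ we get $H_p=1+O(q^{-1.01})$ and $G_p=-\overline{\chi_p(u)}+O(q^{-1/2})$. For $p\mid u$, the list of the $\mathsf J_j$ gives $q^s\mathsf P\ll q^{1/2}$, so $H_p=1+O(q^{-0.01})$ and $G_p\ll q^{1/2}$.

Hence $\mathfrak H_u$ is holomorphic. For large $Z$ we may factor out $\prod_pH_p$, which gives, for bounded $\operatorname{Re}z$,
$$\mathfrak H_u\ll q_u^\epsilon\,Z^{\ell(\operatorname{Re}z-1/2)}\prod_i\big(1+|Q_i(u;z)|\big),\tag{5.2}$$
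where
$$Q_i(u;z)=\sum_{p\in\mathcal P}\chi_p(u)q_p^{-1/2}V_i(q_p/P)(q_p/P)^{\bar z-1/2}.$$

**Region II:** $u=1$, $\operatorname{Re}s\ge0.87$, $\operatorname{Re}w\ge0.95$, $\operatorname{Re}z\ge0.165$.

Here $H_p=1+O(q^{-1.81})$ and $G_p=-1+O(q^{-0.87})$. So $\mathfrak H_1$ is holomorphic and $O(Z^{\ell\operatorname{Re}z})$. With $\mathcal S$ large enough, $H(s)=\prod_pH_p(s,1,1/6)$ satisfies $|H(s)-1|\le1/2$. Moreover
$$\mathfrak H_1(s,1,\tfrac16)=H(s)Z^{\ell/6}A(Z)\big(1+O(P^{-0.87})\big),$$
where, by the prime ideal theorem for ray classes,
$$A(Z)=\prod_i\Big(P^{-1/6}\sum_{p\in\mathcal P}V_i(q_p/P)q_p^{-5/6}\Big)\asymp(\log Z)^{-J_0}.$$

*Proof of Theorem 1.* Suppose $\beta_*>B$, and fix $\sigma$ as in Proposition 5.1.

Move the contours in $I_1$ to real parts $(\beta_*+\epsilon,1+\epsilon,1/6+\epsilon)$. Then move $w$ to real part $0.95$. In the residue at $w=1$, move $z$ to real part $0.165$, crossing $z=1/6$. By (5.1) and the bounds in Region II,
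$$I_1=c_{\mathcal S}A(Z)f(Z)+O\big(Z^{C(\beta_*)-c_1+2\epsilon}\big),\qquad c_1=\min\big(\tfrac{l_y}{20},\tfrac h{600},0.87\sigma\big).$$
Here $c_{\mathcal S}\neq0$ is a constant and
$$f(Z)=\frac1{2\pi i}\int_{(2)}Z^{C(s)}e^{(s-5/6)^2}\frac{H(s)}{L(s,\eta)}\,ds.$$

By (2.2) and Proposition 5.1, $I_1\lessapprox Z^{C(B)}$. Thus $f(Z)\ll_\eta Z^{C(\beta_*)-c}$ for $Z\ge1$, where $c=\frac12\min(c_1,\beta_*-B)$ is independent of $\eta$. Shifting to the right shows that $f$ vanishes to infinite order as $Z\to0$.

The Mellin transform of $f$ therefore continues $H(s)/L(s,\eta)$ holomorphically to $\operatorname{Re}s>\beta_*-c$. Since $H\ne0$ there, no $L(s,\eta)$ vanishes in that half-plane. This contradicts the definition of $\beta_*$.

For a Dirichlet character $\chi$, the Hecke $L$-function of $\chi\circ\mathrm{Norm}$ equals $L(s,\chi)L(s,\chi\chi_{-3})$ up to finitely many Euler factors. This gives the Dirichlet assertion for $s\ne1$, and the case $s=1$ is classical. ∎

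## 6. Proof of Proposition 5.1

For $u\ne1$ the character $\chi^{(u)}$ is nonprincipal, so there is no pole in $w$. Assume $\sigma<10^{-5}$.

### Large and small $u$

Moving $z$ to a large fixed real part $z_1$ gives $I_u\ll q_u^\epsilon Z^{O(1)}(Z^h/q_u)^{z_1}$, with the exponent $O(1)$ independent of $z_1$. So the range $q_u>Z^{h+\sigma}$ is negligible.

For $q_u\le Z^{1/20}$ use the real parts $(7/8+\epsilon,1/2,z_0)$, the convexity bound in $w$, and $Q_i\ll P^{1/2}$. The total has exponent at most
$$C(B)+\tfrac78-B+h(z_0-\tfrac16)-\tfrac12l_y+\tfrac1{20}(\tfrac54-z_0)<C(B)-0.04 .$$

### Classes in the remaining range

Let $Z^{1/20}<q_u\le Z^{h+\sigma}$. These $u$ are not exceptional.

Apart from explicit factors $y^{it}$, the weights in the contour arguments below lie in a bounded family independent of $Z$. Choose $T$ with $\log Z\le T\lessapprox1$ so that their Mellin tails beyond $T$, and those of $\Psi_0,\Psi_1$, are negligible.

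Let $a_j(u)$ be the maximum of $0.51$ and the real parts of the zeros of height at most $10jT$ of the functions $L(s,\psi\chi^{(u)})$, $\psi\in\Theta$. This sequence is nondecreasing and at most $7/8$. Choose $1\le j\le\log Z$ with $a_{j+1}(u)-a_j(u)\ll1/\log Z$, and put $a(u)=a_j(u)$. By (S2), these functions and their conjugates satisfy
$$L,\ 1/L,\ L'/L\lessapprox1\qquad\big(\operatorname{Re}s\ge a(u)+\epsilon,\ |\operatorname{Im}s|\le(10j+9)T\big).\tag{6.1}$$

Move $I_u$ to real parts $(2,1/2,z_0)$. Truncate to $|\operatorname{Im}w|,|\operatorname{Im}z|\le T$ and $|\operatorname{Im}s|\le2T$. Then move $s$ to real part $a(u)+\epsilon$; the Gaussian makes the horizontal segments negligible. By (5.1) and (5.2),
$$I_u\lessapprox Z^{C(a(u))+h(z_0-1/6)-(l_y+\ell)/2}\,q_u^{-z_0}\,\mathcal L(u)\prod_i(1+|Q_i(u)|).\tag{6.2}$$
Here $\mathcal L(u)=1+\max_{|t|\le T}|L(\frac12+it,\chi^{(u)})|$, and $Q_i(u)=Q_i(u;z)$ at the point $z$ of the truncated contour that maximizes the product.

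Divide the $u$ into $\lessapprox1$ classes, on each of which $q_u$, $Z^{a(u)}$, $\mathcal L(u)$ and every $1+|Q_i(u)|$ are constant within a factor $2$. Let $\mathcal B$ be the class with the largest contribution. Along a subsequence we have, on $\mathcal B$,
$$q_u\asymp U=Z^{d+o(1)},\qquad\#\mathcal B=U^{1-\rho+o(1)},\qquad2a(u)-1\to\delta,$$
$$\mathcal L(u)=U^{\nu+o(1)},\qquad(1+|Q_i(u)|)^2=P^{\gamma_i+o(1)}.$$
Here $1/50\le\delta\le3/4$, and (6.1) gives $0\le\gamma_i\le\delta$. Let $\gamma$ be the mean of the $\gamma_i$, and put
$$\Xi=\frac1h\Big(\frac\delta2+\frac{\ell\gamma}2-\frac{89}{4000}\Big)\in[-0.03,\,0.53].$$
Our parameters satisfy $\frac12-B+\frac56h-\frac12(l_y+\ell)=-\frac{89}{4000}-\frac1{24000}$. So by (6.2), $\mathcal B$ contributes $\lessapprox Z^{C(B)+E}$, where
$$E=-\frac1{24000}+(d-h)(1-z_0-\Xi)+d(\Xi-\rho+\nu).$$
As $d\le h+\sigma$ and $0<1-z_0-\Xi<1$, it suffices to prove
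$$\rho-\nu\ge\Xi-10^{-5}.\tag{6.3}$$

A smooth dyadic decomposition gives a plain sum $S_1$, with data depending on $u$, such that $\mathcal L(u)\lessapprox|S_1(u)|$. (The constant $1$ is itself a plain sum.) Hence (Q2a) gives
$$\rho\ge4\nu\ge0.\tag{6.4}$$

### Zero detection

Put $\varphi=\delta-\rho$, and suppose $\varphi>1/50$. Then $\delta>1/50$. So for each $u\in\mathcal B$, some character $\psi_u=\psi\chi^{(u)}$ has a zero $s_0$ of real part $a=a(u)$ and height at most $10jT$.

Fix $t=1+\varphi/(\frac56-\delta)-\sigma>1$. Let $V$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
$$\sum_{l,n}\mu(l)\frac{\psi_u(ln)}{q_{ln}^{s_0}}V\Big(\frac{q_l}{U^t}\Big)\Big[V\Big(\frac{q_{ln}}{U^{t+3}}\Big)-V\Big(\frac{2q_{ln}}{U^t}\Big)\Big]=-1+o(1).$$
Indeed, for the first term in the bracket, each sum over $n$ equals $L(s_0,\psi_u)=0$ up to a negligible error. The second term contributes exactly $-1$, by Möbius inversion.

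Partition $l$ and $n$ dyadically, and separate them by Mellin inversion truncated at $T$. This produces a Möbius sum $\mathcal M$ and a plain sum $S$, of lengths $X_1\ll U^t$ and $X_2\gg U^t/X_1$, with
$$(X_1X_2)^{a-1/2}\lessapprox|\mathcal M(u)S(u)|.$$
On the other hand, (6.1) and the functional equation give
$$\mathcal M(u)\lessapprox X_1^{a-1/2},\qquad S(u)\lessapprox\min(X_2,U/X_2)^{a-1/2}.$$

Pass to a subset of $\mathcal B$ of size $U^{1-\rho+o(1)}$ on which $\psi,X_1,X_2$ are constant, and write $X_1=U^{r+o(1)}$, $X_2=U^{m+o(1)}$. Comparing the bounds gives
$$r\le t\le r+m,\qquad0\le m\le\tfrac12,\qquad|\mathcal M(u)|^2=U^{\delta r+o(1)},\qquad|S(u)|^2=U^{\delta m+o(1)}.$$

If $r\ge1$, then (Q2c) gives $\varphi\le(\frac56-\delta)(r-1)$, which contradicts $r\le t$. Hence $1/2\le r<1$ and
$$r+m\ge1+\frac{\varphi}{5/6-\delta}-\sigma.\tag{6.5}$$

### Applying the moments

We have $\ell/d>1/5$ and $d\ge1/20$. Given $0\le\lambda\le1/5$, select the $Q_i$ in decreasing order of $\gamma_i$ for as long as their total length exponent in base $U$ stays below $\lambda$. Discard those with $\gamma_i=0$. The squared modulus of the resulting product is at least $U^{\gamma\lambda-O(\sigma)}$ on $\mathcal B$.

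Apply (Q2b) to $\mathcal M$ times this product, with $\lambda=\min(\frac{1-r}2,\frac15)$. Both length conditions hold, since $r\ge1/2$. We obtain
$$\rho\ge\delta r+\gamma\min\Big(\frac{1-r}2,\frac15\Big)-O(\sigma).\tag{6.6}$$

Next apply Theorem 2, with second factor $S$ and first factor either $S_1$ or $S$. This gives
$$\rho\ge\max(2\nu,\delta m)+\delta m+\gamma\min\Big(\frac7{18}(1-2m),\frac15\Big)-O(\sigma).\tag{6.7}$$

The constants in $O(\sigma)$ are absolute, and all the variables lie in a fixed compact set. By compactness, the next lemma gives (6.3) once $\sigma$ is below an absolute constant. This proves Proposition 5.1.

## 7. The exponent inequality

**Lemma 7.1.** *Let $1/50\le\delta\le3/4$, $0\le\gamma\le\delta$, $\rho\ge4\nu\ge0$ and $\varphi=\delta-\rho$. Suppose that $\varphi\le1/50$, or that (6.5)–(6.7) hold with $\sigma=0$ for some $r\le1$ and $0\le m\le1/2$. Then $\rho-\nu\ge\Xi$.*

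*Proof.* Put $y=\delta-\gamma\in[0,\delta]$ and $\Delta=\frac34\delta-\rho+\nu$. The assertion is equivalent to
$$\Delta\le\Lambda:=\frac{89+40\delta+345y}{3180}.$$
Note that $\Lambda\ge0.0279+0.0125\delta+0.108y$.

From $\rho\ge4\nu$ we get $\Delta\le\frac34\varphi$. This settles the case $\varphi\le1/50$, so assume $\varphi>1/50$.

Put $x=1-2m$. By (6.7), $\varphi\le\delta x$. We also have $\varphi\le(1-r)(\delta+y)/2$. For $r\ge3/5$ this is (6.6). For $r<3/5$, (6.5) gives $x<1/5$, and so $\varphi\le\delta/5\le(1-r)\delta/2$. Substituting in (6.5),
$$x+2\mathcal K\varphi\le1,\qquad\mathcal K:=\frac1{5/6-\delta}+\frac2{\delta+y}.\tag{7.1}$$

We shall use Cauchy–Schwarz in the form
$$\Big(\sum1/t_i\Big)^{-1}\le\sum\omega_i^2t_i\qquad\Big(t_i>0,\ \sum\omega_i=1\Big).\tag{7.2}$$

**Case $x\ge1/2$.** By (7.1), and (7.2) with weights $(0.4,0.6)$,
$$\Delta\le\frac3{16\mathcal K}\le0.025+0.00375\delta+0.03375y\le\Lambda.$$

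**Case $x<1/2$.** Now $\frac7{18}x<\frac15$. Put
$$A_1=\frac{2\delta+7y}9\le A_2=\frac{11\delta+7y}{18},\qquad\vartheta=\frac\varphi x.$$
The two parts of (6.7) give $\Delta\le\varphi/2+A_1x/4$ and $\vartheta\le A_2$. Together with $\Delta\le\frac34\varphi$ and (7.1), this yields
$$\Delta\le\frac{\min(3\vartheta,\ 2\vartheta+A_1)}{4(1+2\mathcal K\vartheta)}.$$
The right side is increasing on $[0,A_1]$ and monotone on $[A_1,A_2]$. So it suffices to check $\vartheta=A_1$ and $\vartheta=A_2$.

At $\vartheta=A_1$, inequality (7.2) with weights $(0.375,0.295,0.33)$ bounds the value by
$$\Big(\frac{12}{2\delta+7y}+\frac8{3(5/6-\delta)}+\frac{16}{3(\delta+y)}\Big)^{-1}\le0.0272+0.0113\delta+0.103y\le\Lambda.$$

At $\vartheta=A_2$, put $\kappa=6\delta/(5-6\delta)$. Using $\delta/(\delta+y)\ge1-y/\delta$, the value is
$$\frac{13\delta+14y}{36+4\mathcal K(11\delta+7y)}\le g(y):=\frac{13\delta+14y}{124+44\kappa+(28\kappa-32)y/\delta}.$$
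If $\kappa\ge8/7$, then $g(y)\le g(0)+\frac{14}{174}y$, and $\frac{14}{174}<0.108$. If $\kappa<8/7$, then $g$ is convex on $[0,\delta]$. In both cases it is enough to verify $g\le\Lambda$ at $y=0$ and $y=\delta$, where
$$g(0)=\frac{13\delta(5-6\delta)}{620-480\delta},\qquad g(\delta)=\frac{27\delta(5-6\delta)}{460-120\delta}.$$
After clearing denominators, these two inequalities become
$$11442\delta^2-11231\delta+2759\ge0,\qquad23448\delta^2-13144\delta+2047\ge0.$$
Their discriminants are $-138551$ and $-19227488$, so both hold. ∎

This completes the proof of Theorem 1.
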